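\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ha}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\fr}{\mathfrak r}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Exc}{Exc}
\newcommand{\step}[2]{\par\medskip\noindent{\bf Step #1.} {\it #2}\par}

\begin{document}

\title{Second Order Asymptotic Development for the Multiphase Cahn--Hilliard Functional}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

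\begin{abstract}\noindent
The second order term in the asymptotic development by $\Gamma$-convergence is computed for the vector-valued Cahn--Hilliard functional with several wells and prescribed mass. It is the sum of a bulk term, a surface term, and a line tension carried by the triple junctions. The result holds in every dimension $n\ge2$ and at every minimizer of the limit partition problem, which may be singular, degenerate, or non-isolated. The one-dimensional connections between the wells are assumed to be unique and nondegenerate. When there are more than three wells, the ratios of the surface tensions are assumed to be less than $\sqrt2$.
\end{abstract}

\section{Introduction}

The subject of this paper is the multiphase Cahn--Hilliard functional
\begin{equation}\label{CH}
\mathcal W_\eps(u):=\int_\Omega\big(W(u)+\eps^2|\nabla u|^2\big)\,dx .
\end{equation}
Here $\Omega\subset\R^n$, $n\ge2$, is a bounded connected open set with smooth boundary, and $W:\R^d\to[0,\infty)$ vanishes exactly at $N\ge2$ points $a_1,\dots,a_N$. The admissible maps satisfy
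\begin{equation}\label{mass}
u\in H^1(\Omega;\R^d),\qquad \int_\Omega u\,dx=m ,
\end{equation}
and $\mathcal W_\eps:=+\infty$ on the rest of $L^1(\Omega;\R^d)$.

Following Anzellotti and Baldo \cite{AB}, the terms $\mathcal W^{(i)}$ of the \emph{asymptotic development by $\Gamma$-convergence} are the $\Gamma$-limits in $L^1$ of
\[
\mathcal W^{(0)}_\eps:=\mathcal W_\eps,\qquad
\mathcal W_\eps^{(i)}:=\frac{\mathcal W_\eps^{(i-1)}-\inf\mathcal W^{(i-1)}}{\eps}.
\]
The term of order zero has infimum $0$, so the first order term is the $\Gamma$-limit of $\F_\eps:=\mathcal W_\eps/\eps$. It was identified in \cite{Mo,St} for $d=1$, in \cite{FT} for two wells in $\R^d$, and in \cite{Ba} in general. It is finite exactly on the maps $u\in BV(\Omega;\{a_1,\dots,a_N\})$ of mass $m$, where it equals
\[
\F_0(u):=\sum_{i<j}\sigma_{ij}\Ha^{n-1}(\Sigma_{ij}),\qquad
E_i:=\{u=a_i\},\quad \Sigma_{ij}:=\Omega\cap\partial^*E_i\cap\partial^*E_j .
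\]
The surface tension $\sigma_{ij}$ is the energy of the optimal profile $z_{ij}$ joining $a_i$ to $a_j$.

Our purpose is to compute $\mathcal W^{(2)}$. For $\lambda\in\R^d$ put
\begin{equation}\label{Kdef}
\begin{split}
\mathcal K(u,\lambda):={}&-\frac12\sum_i|E_i|\,\lambda\cdot A_i^{-1}\lambda
+\sum_{i<j}(\lambda\cdot b_{ij})\,\Ha^{n-1}(\Sigma_{ij})\\
&+\sum_{i<j<k}\tau_{ijk}\,\Ha^{n-2}(J_{ijk}).
\end{split}
\end{equation}
Here $A_i:=D^2W(a_i)$, the vector $b_{ij}$ is a first moment of $z_{ij}'$, and $J_{ijk}$ is the set of triple junction points of the phases $i,j,k$. The \emph{line tension} $\tau_{ijk}$ is given by the planar cell formula \eqref{tau}. Let $\V$ be the span of the differences $a_i-a_j$, and let $\lambda(u)\in\V$ be the Lagrange multiplier of a minimizer $u$ of $\F_0$. We prove in Theorem \ref{main} that
\begin{equation}\label{formula}
\mathcal W^{(2)}(u)=\max_{\gamma\in\V^\perp}\mathcal K(u,\lambda(u)+\gamma)
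\end{equation}
at every such $u$, and that $\mathcal W^{(2)}=+\infty$ elsewhere. Explicitly, for every minimizer $u_0$ of $\F_0$:
\begin{itemize}
\item[(a)] every family $u_\eps\to u_0$ in $L^1$ satisfies
\[
\F_\eps(u_\eps)\ge\F_0(u_0)+\eps\,\mathcal W^{(2)}(u_0)-o(\eps);
\]
\item[(b)] some family $u_\eps\to u_0$ in $L^1$ satisfies
\[
\F_\eps(u_\eps)\le\F_0(u_0)+\eps\,\mathcal W^{(2)}(u_0)+o(\eps).
\]
\end{itemize}
Consequently
\[
\min\mathcal W_\eps=\eps\min\F_0+\eps^2\min\mathcal W^{(2)}+o(\eps^2),
\]
and an optimal partition can be a limit of minimizers of \eqref{CH} only if it minimizes \eqref{formula}.

The first second order result for a double well in dimension $n\ge2$ is due to Dal Maso, Fonseca, and Leoni \cite{DFL}. They showed that $\mathcal W^{(2)}$ vanishes on minimizers for an even scalar potential with subquadratic wells, an anisotropic gradient term, and a constant Dirichlet condition. Leoni and Murray \cite{LM1,LM2} then solved the isotropic scalar problem without boundary conditions for $n\le7$. Dirichlet problems whose limit has no interface are treated in \cite{FKL,CS}. All these works concern $d=1$, and those with interfaces rely on rearrangements. To our knowledge, $\mathcal W^{(2)}$ was not known for vector-valued maps, even with two wells. For $d=1$ and $N=2$, formula \eqref{formula} is that of Leoni and Murray for quadratic wells, now valid in all dimensions.

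The last term in \eqref{Kdef} has no scalar counterpart. A line tension at three-phase contact lines was postulated by Gibbs and has long been studied in the square-gradient theory of fluids (see \cite{RW,KB,LWS}). In \cite{ABS} a line energy is obtained from an additional boundary potential, whereas here it is produced by \eqref{CH} itself. Entire planar minimizers with a triple junction were constructed in \cite{AG,SS}.

Our proof starts from the identity
\[
\frac{d}{d\eps}\min\F_\eps=\int_\Omega\Big(|\nabla u_\eps|^2-\frac{W(u_\eps)}{\eps^2}\Big)dx ,
\]
valid for minimizers $u_\eps$ and almost every $\eps$. Differentiation in $\eps$ was used by Struwe \cite{Str} for Ginzburg--Landau energies, and the integrand is the one in the formula of Kerins and Boiteux \cite{KB} for the line tension. We show that this integrand is bounded in $L^1$, does not concentrate on singularities of codimension three, and has an explicit limit (Theorem \ref{disc}). Both (a) and (b) follow, so no recovery sequence has to be constructed near the singular set.

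A few words on the hypotheses are in order. The uniqueness of $z_{ij}$ excludes transitions between different profiles inside an interface, which would carry their own energy of codimension two (see \cite{Sc}). The condition on the tensions for $N\ge4$ excludes quadruple junctions of codimension two and the wetting of a junction by a fourth phase. We do not treat anisotropic gradient terms or degenerate wells. Nothing is assumed on the minimizers of $\F_0$.

\section{Preliminaries}

We assume that $W\in C^3(\R^d)$, that $W^{-1}(0)=\{a_1,\dots,a_N\}$, and that for some $c,M_0>0$
\begin{equation}\label{H1}
A_i=D^2W(a_i)>0,\qquad \nabla W(p)\cdot p\ge c|p|^2\quad\text{for }|p|\ge M_0 .
\end{equation}
Let $d_W$ be the geodesic distance of the length element $2\sqrt W|dp|$, and let $\sigma_{ij}:=d_W(a_i,a_j)$. For distinct indices we require
\begin{equation}\label{H2}
\sigma_{ij}<\sigma_{ik}+\sigma_{kj},\qquad\text{and}\qquad
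\max\sigma_{ij}<\sqrt2\,\min\sigma_{ij}\quad\text{if }N\ge4 .
\end{equation}
Then $\int_\R(W(w)+|w'|^2)\,dt$ attains its minimum $\sigma_{ij}$, among curves from $a_i$ to $a_j$, at some $z_{ij}$. We assume that
\begin{equation}\label{H3}
\begin{gathered}
z_{ij}\text{ is unique up to translations, and }z_{ij}'\text{ spans the kernel}\\
\text{of }\mathcal L:=-2\partial_t^2+D^2W(z_{ij})\text{ in }L^2(\R;\R^d).
\end{gathered}
\end{equation}
Finally, we assume that
\begin{equation}\label{H4}
\begin{gathered}
m/|\Omega|\text{ lies in the convex hull of the wells, but not in that}\\
\text{of a subfamily whose affine span has dimension less than }\dim\V .
\end{gathered}
\end{equation}
For affinely independent wells, \eqref{H4} says that every phase has positive prescribed volume.

The profile $z=z_{ij}$ tends to the wells exponentially and satisfies $2z''=\nabla W(z)$, $|z'|^2=W(z)$, and $\int|z'|^2=\sigma_{ij}/2$. We fix its translation and define $b_{ij}=b_{ji}$ by
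\begin{equation}\label{center}
\int_\R t\,|z_{ij}'|^2\,dt=0,\qquad b_{ij}:=\int_\R t\,z_{ij}'\,dt .
\end{equation}
We use a standard consequence of \eqref{H3} (cf.\ \cite{Sc}): if $w$ joins $a_i$ to $a_j$ and has energy $\sigma_{ij}+\eta$ with $\eta$ small, then
\begin{equation}\label{coercive}
\min_{b\in\R}\|w-z(\cdot-b)\|^2_{H^1(\R)}\le C\eta .
\end{equation}
Indeed, minimizing sequences avoid the other wells by \eqref{H2}, so after translation they converge to $z$ in $H^1$. One then expands the energy at the translate of $z$ closest in $L^2$, and uses the positivity of $\mathcal L$ on $(z')^\perp$.

A \emph{partition} is a map $\chi\in BV_{\rm loc}(\R^n;\{a_1,\dots,a_N\})$. Its energy measure is $\mu_\chi:=\sum_{i<j}\sigma_{ij}\Ha^{n-1}|_{\Sigma_{ij}}$, with support $S(\chi)$. It is \emph{minimizing} if no compactly supported change lowers the energy. In that case $r^{1-n}\mu_\chi(B_r(x))$ is nondecreasing in $r$ and is constant only for cones with vertex $x$, and tangent cones exist and are minimizing. A partition into two half-spaces is called \emph{flat}.

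Fix three phases. Denote their three tensions and profiles by $\sigma_l$ and $z_l$, $l=1,2,3$, and put $\sigma_*:=\sigma_1+\sigma_2+\sigma_3$. Choose unit vectors $\bt_l\in\R^2$ with $\sum\sigma_l\bt_l=0$, and let $\bn_l$ be $\bt_l$ rotated by $\pi/2$. Let $Y_2$ be the partition of $\R^2$ into the three phases whose $l$-th interface is the ray $\R_+\bt_l$, and orient $z_l$ in the direction $\bn_l$. A \emph{triple junction} is a partition $Y(x)=Y_2(Px)$, where the $2\times n$ matrix $P$ has orthonormal rows. Its \emph{spine} is $\ker P$. For $\bar c\in\R^2$ with $|\bar c|\le1$,
\begin{equation}\label{param}
\int_{B_1}|Y_2(Px)-Y_2(P'x-\bar c)|\,dx\quad\text{is comparable to}\quad|P-P'|+|\bar c| .
\end{equation}
We let $J_{ijk}$ be the set of points of $\Omega$ at which some tangent cone of $u$ is a triple junction of the phases $i,j,k$.

Consider the triangle $\Delta_R:=\{\bar x\in\R^2:\max_l\bar x\cdot\bt_l<R\}$. Let $z_l^R(t)$ be equal to $z_l(t)$ for $|t|\le\sqrt R$, equal to the wells for $|t|\ge\sqrt R+1$, and affine in between. For large $R$ define
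\begin{equation}\label{tau}
\tau(R):=\min\int_{\Delta_R}\big(W(v)+|\nabla v|^2\big)d\bar x-\sigma_*R,
\qquad \tau_{ijk}:=\lim_{R\to\infty}\tau(R),
\end{equation}
where the minimum is over maps with $v(\bar x)=z_l^R(\bar x\cdot\bn_l)$ on the $l$-th side.

Let $u$ minimize $\F_0$. Since $\Omega$ is connected, \eqref{H4} implies that the vectors $\int_\Omega u\dv X$, $X\in C_c^\infty(\Omega;\R^n)$, fill $\V$. Hence there is a unique multiplier $\lambda(u)\in\V$ such that, for all these $X$,
\begin{equation}\label{laplace}
\sum_{i<j}\sigma_{ij}\int_{\Sigma_{ij}}\dv_{\Sigma_{ij}}X\,d\Ha^{n-1}=\lambda(u)\cdot\int_\Omega u\dv X\,dx .
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{H1}--\eqref{H4}. Then $(\F_\eps-\min\F_0)/\eps$ $\Gamma$-converges in $L^1(\Omega;\R^d)$ to the functional given by \eqref{formula} on the minimizers of $\F_0$ and by $+\infty$ elsewhere. The limit \eqref{tau} exists and is finite whenever $J_{ijk}\ne\emptyset$ for some minimizer, and every term in \eqref{Kdef} is finite.
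\end{theorem}

A term with $J_{ijk}=\emptyset$ or $\tau_{ijk}=0$ is read as zero. The value $+\infty$ follows from the first order $\Gamma$-liminf inequality. The remaining assertions are contained in Theorems \ref{disc}, \ref{liminf}, and \ref{limsup}.

\medskip\noindent\textbf{Example.}
On $\R^2=\mathbb C$ let $W(p)=|p|^4-\frac23\operatorname{Re}p^3-|p|^2+\frac23$, whose wells are the cube roots of unity. The connections are unique and run along the sides of the triangle of the wells \cite{Ge}. With $s=p_1+\frac12$ one has $W=(p_2^2-\frac34)^2+s^2(s^2-\frac83s+\frac32+2p_2^2)$. This gives \eqref{H3}, $\sigma_{ij}=\sqrt3$, $b_{ij}=0$, and $A_i=6\,\mathrm{Id}$. In our normalization, the calibration identity of Geng \cite{Ge} reads
\[
W(v)+|\nabla v|^2=\mathcal Q\big(\nabla v-\mathcal N(v)\big)+\dv\big[\nabla\Psi(v)\big]-\tfrac23\det\nabla v,
\]
where $\mathcal Q(M)=|M|^2+\frac23\det M\ge0$, $\Psi(p)=\frac23|p|^2+\frac19\operatorname{Re}p^3-\frac16|p|^4$, and
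\[
\mathcal N(p)=\tfrac12\begin{pmatrix}1+p_1&-p_2\\-p_2&1-p_1\end{pmatrix}-p\otimes p .
\]
For the boundary data in \eqref{tau}, the last two terms integrate to $3\sqrt3R-\sqrt3/2$. The first term vanishes for $v=\sum a_je^{a_j\cdot\bar x}/\sum e^{a_j\cdot\bar x}$, which attains these data up to $O(e^{-c\sqrt R})$. Thus, at every minimizer,
\[
\mathcal W^{(2)}(u)=-\frac{|\Omega|}{12}|\lambda(u)|^2-\frac{\sqrt3}2\,\Ha^{n-2}(J_{123}).
\]

We close the section with three facts on partitions. The first two are classical in spirit (cf.\ \cite{Le}).

\begin{lemma}\label{sharp}
There are $\eta_*,\eta_0>0$ such that the following holds for every minimizing partition $\chi$ of $\R^n$.
\begin{itemize}
\item[(i)] Let $\mathcal I$ be a set of at most three wells. If $|\{\chi\notin\mathcal I\}\cap B_r|\le\eta_*r^n$, then $\chi\in\mathcal I$ a.e.\ in $B_{r/2}$.
\item[(ii)] If $n=2$ and $\chi$ is a cone, then it is constant, flat, or a triple junction.
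\item[(iii)] Let $Y$ be a triple junction. If $\int_{B_1}|\chi-Y|\le\eta_0$ and $\mu_\chi(B_r(x))\le\mu_Y(B_1)r^{n-1}$ for all $x$ and $r$, then $\chi$ is a translate of a triple junction with the same phases.
\end{itemize}
\end{lemma}

\begin{proof}
(i) There is a probability vector $(p_i)$ on $\mathcal I$ with $\sum_ip_i\sigma_{ij}<\sigma_{jk}$ whenever $a_j\in\mathcal I$ and $a_k\notin\mathcal I$. For $N\le3$ this follows from the strict triangle inequality, and for $N\ge4$ equal weights will do. Let $F=\{\chi\notin\mathcal I\}$ and $v(s)=|F\cap B_s|$. Replace $\chi$ by $a_i$ on $F\cap B_s$, and average the minimality inequalities with the weights $p_i$. This gives $\operatorname{Per}(F;B_s)\le Cv'(s)$ for a.e.\ $s$. Hence $v^{(n-1)/n}\le Cv'$, and (i) follows by integration.

(ii) Suppose that $a_i$ occupies two sectors. One of the two gaps between them has angle less than $\pi$. Cut a triangle off the tip of this gap and fill it with $a_i$. The energy strictly decreases, by the coarea formula for $d_W(a_i,\chi)$ and because a chord is shorter than two radii. So each phase occupies at most one sector.

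If there are four or more sectors, then $N\ge4$ and two adjacent rays $\bt,\bt'$, with tensions $\sigma,\sigma'$, make an angle at most $\pi/2$. By \eqref{H2}, $|\sigma\bt+\sigma'\bt'|$ exceeds every tension. Moving their common endpoint in the direction $\sigma\bt+\sigma'\bt'$, and joining it to the origin by a new interface, lowers the energy. Thus there are at most three sectors, and stationarity determines the angles.

(iii) We first show by induction on $n$ that a minimizing cone whose phases are exactly those of $Y$ has density at least that of $Y$, with equality only for triple junctions. For $n=2$ this is (ii).

Let $n\ge3$. Some $x\ne0$ belongs to the supports of all three phases. Otherwise $S(\chi)\cap\mathbb S^{n-1}$ would contain two disjoint compact sets, each the link of a cone which is locally a perimeter minimizing boundary away from the origin. At a pair of closest points the tangent cones lie in half-spaces, so both points are regular. Frankel's second variation argument \cite{Fr} along the geodesic joining them then gives a contradiction.

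By (i), a tangent cone at $x$ contains all three phases. It splits off a line, so by induction the density at $x$ is at least that of $Y$. The same then holds at the vertex. In case of equality the cone is invariant in the direction $x$, and we apply the induction hypothesis again.

Now let $\chi$ be as in (iii), with $\eta_0$ small. By (i), only the phases of $Y$ occur in $B_{1/2}$. Take a small fixed triangle $\Delta_c$ orthogonal to the spine. Again by (i), only the phase of $Y$ occurs near each vertex, and only the two phases of $Y$ occur near each side. The Knaster--Kuratowski--Mazurkiewicz lemma yields a point in the supports of all three phases. The density at this point is at least that of $Y$. The density ratio there is therefore constant, so $\chi$ is a cone, and we are in the equality case.
\end{proof}

\section{The Discrepancy Measure}

Let $\mathcal E_\eps(u):=\int_\Omega(\eps^{-1}W(u)+\eps|\nabla u|^2)\,dx$, with no constraint. Fix $\Lambda>0$. We call $u$ \emph{admissible with forcing} $f$ if $|u|\le\Lambda$, $\|f\|_{C^2(\overline\Omega)}\le\Lambda$, and
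\begin{gather}
\mathcal E_\eps(u)\le\mathcal E_\eps(v)+\Lambda\|u-v\|_{L^1}\quad\text{for all }v\in H^1(\Omega;\R^d),\label{adm1}\\
-2\eps\Delta u+\eps^{-1}\nabla W(u)=f\ \text{ in }\Omega,\qquad\partial_\nu u=0\ \text{ on }\partial\Omega.\label{adm2}
\end{gather}
We write $\xi_\eps(u):=|\nabla u|^2-\eps^{-2}W(u)$.

\begin{theorem}\label{disc}
Assume \eqref{H1}--\eqref{H3}. Along a sequence $\eps\to0$, let $u_\eps$ be admissible with forcing $f_\eps$, and suppose that $u_\eps\to u$ in $L^1$ and $f_\eps\to f$ uniformly. Then $\xi_\eps(u_\eps)$ is bounded in $L^1(\Omega)$ and converges, weakly$^*$ as measures on $\overline\Omega$, to
\begin{equation}\label{limitmeasure}
-\frac12\sum_i f\cdot A_i^{-1}f\;dx|_{E_i}+\sum_{i<j}f\cdot b_{ij}\;\Ha^{n-1}|_{\Sigma_{ij}}+\sum_{i<j<k}\tau_{ijk}\,\Ha^{n-2}|_{J_{ijk}} .
\end{equation}
The limit \eqref{tau} exists and is finite if $J_{ijk}\neq\emptyset$.
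\end{theorem}

\begin{proof}
The plan is as follows. Steps 2--5 concern two-phase regions. They follow De Giorgi's scheme for minimal boundaries (see \cite{Ma}, and \cite{Sa,Wa} for scalar phase transitions) and end with a pointwise expansion of the discrepancy. Steps 6 and 7 deal with $\partial\Omega$ and produce a monotonicity formula. In Steps 8--10 we prove that a diffuse triple junction is regular down to the scale $\eps$. There we combine the linearized problem of Simon \cite{Si1} with his blow-up method from \cite{Si2}. The line tension is identified in Step 11, and Step 12 puts the pieces together.

Constants depend only on $\Omega$, $W$, and $\Lambda$, unless otherwise stated. We usually omit the index of a sequence, and we pass to subsequences freely.

\step{1}{Rescaling, basic estimates, and blow-downs.}

For an admissible $u$ put $\Omega_\eps:=\Omega/\eps$, $U(x):=u(\eps x)$, and
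\[
e:=W(U)+|\nabla U|^2,\quad \xi:=|\nabla U|^2-W(U),\quad T:=e\,\mathrm{Id}-2(\nabla U)^T\nabla U .
\]
Let $E(U;B):=\int_Be$. With $f$ evaluated at $\eps x$, we have $\xi_\eps(u)(\eps x)=\eps^{-2}\xi(x)$ and
\begin{equation}\label{EL}
-2\Delta U+\nabla W(U)=\eps f,\qquad \dv T=\eps f\cdot\nabla U\qquad\text{in }\Omega_\eps .
\end{equation}
By elliptic estimates $U$ is bounded in $C^{1,1/2}$. All radii below are at most $r_0/\eps$, with $r_0$ small.

Extend $U$ evenly across $\partial\Omega_\eps$ by reflection along the normals. On a ball $B_r$ meeting the boundary, this reflection is $(1+C\eps r)$-bi-Lipschitz. Given $V$ equal to $U$ outside $B_r$, apply \eqref{adm1} to the inner part of $V$ and to the reflection of its outer part. The choice $V=a_1$ in $B_{r-1}$ gives $E(U;B_r)\le Cr^{n-1}$. It follows that for every such $V$
\begin{equation}\label{almost}
E(U;B_r)\le E(V;B_r)+C\eps\|U-V\|_{L^1}+C\omega r^{n-1},
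\end{equation}
where $\omega:=0$ if $B_r\subset\Omega_\eps$ and $\omega:=\eps r$ otherwise.

Fix a small $\delta_0$ such that $W$ is uniformly convex on each ball $B_{2\delta_0}(a_i)$, and let $Z:=\{\min_i|U-a_i|\ge\delta_0\}$. If $a_i$ is the well nearest to $U(x)$, then
\begin{align}
|U-a_i|+|\nabla U|&\le C\big(\eps+e^{-c\dist(x,Z)}\big),\label{decay1}\\
|U-a_i-\eps A_i^{-1}f|+|\nabla U|&\le C\big(\eps^2+e^{-c\dist(x,Z\cup\partial\Omega_\eps)}\big)\quad\text{in }\Omega_\eps.\label{decay2}
\end{align}
Indeed, away from $Z$ the two differences solve systems $-2\Delta v+M(x)v=O(\eps)$ and $-2\Delta v+M(x)v=O(\eps^2)$ with $M\ge c$. The first also satisfies the Neumann condition. It suffices to test with $v$ times an exponential weight and a cutoff, and to apply local estimates.

For a pair $i\ne j$ write $\sigma=\sigma_{ij}$ and $z=z_{ij}$. For a unit vector $\nu$ set
\[
\phi:=\tfrac12\big(\sigma+d_W(a_i,\cdot)-d_W(a_j,\cdot)\big)\in[0,\sigma],\qquad q_\nu:=e-\nu\cdot\nabla(\phi(U)).
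\]
Since $\phi$ is $1$-Lipschitz for $d_W$, at a.e.\ point $\nabla(\phi(U))=p\cdot\nabla U$ for some $p\in\R^d$ with $|p|\le2\sqrt{W(U)}$. In coordinates $(x',t)$ with $t=x\cdot\nu$ we have $q_\nu=W-|p|^2/4+|\nabla'U|^2+|U_t-p/2|^2$. Therefore
\begin{gather}
|\nabla'U|^2+(|U_t|-\sqrt W)^2\le q_\nu,\qquad |2U_t\cdot\nabla'U-\nabla'(\phi(U))|\le q_\nu,\label{q1}\\
|\xi|+|2(\nabla U)^T\nabla U-e\,\nu\otimes\nu|\le C\sqrt{e\,q_\nu}.\label{q2}
\end{gather}

Consider a sequence of admissible maps, of points $x\in\overline\Omega_\eps$, and of radii $r\to\infty$ with $\eps r\to0$. By the compactness and $\Gamma$-convergence theorem of \cite{Ba}, by \eqref{almost}, and by the usual gluing in a layer of width one, $U(x+r\,\cdot)$ converges in $L^1_{\rm loc}$ to a minimizing partition $\chi$, and the rescaled energy measures converge to $\mu_\chi$. We call $\chi$ a \emph{blow-down}. If $\dist(x,\partial\Omega_\eps)/r$ is bounded, $\chi$ is even with respect to a hyperplane, the \emph{mirror}. Applying \eqref{q2} around $\mu_\chi$-a.e.\ point, with $\nu$ the normal there, we obtain (cf.\ \cite{LuM})
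\begin{equation}\label{stress}
2(\nabla U)^T\nabla U\,dx\ \rightharpoonup\ \nu\otimes\nu\,\mu_\chi\qquad\text{after rescaling}.
\end{equation}
The same convergences hold for $r=1/\eps$. The limit is then the reflected partition $u$, which minimizes in balls of radius $\rho$ up to an error $C\rho^n$. Its tangent cones are blow-downs, by a diagonal argument.

We next show that
\begin{equation}\label{density}
E(U;B_r(x))\ge cr^{n-1}\qquad\text{for }x\in Z,\ r\ge1 .
\end{equation}
This is clear for bounded $r$. By Lemma \ref{sharp}(i), a minimizing partition with small energy in $B_1$ is constant in $B_{1/2}$. Taking blow-downs, we find for each small $\eta$ a radius $R_\eta$ with this property: if $r\ge R_\eta$, if $\eps r$ is small, and if $r^{1-n}E(U;B_r)\le\eta$, then the same bound holds for all radii in $[r/16,r/4]$. If \eqref{density} failed for every $c$ and $r_0$, we could iterate and pass to the limit. This would give a bounded entire minimizer $U_\infty$ with $0\in Z$ and $E(U_\infty;B_r)=o(r^{n-1})$. Along a subsequence, $U_\infty(r\,\cdot)$ would converge to a constant well $a$. But the density theorem of \cite{AF} states that a bounded entire minimizer with $|U_\infty(0)-a|\ge\delta_0$ satisfies $|\{|U_\infty-a|>\delta_0/2\}\cap B_r|\ge cr^n$ for large $r$. This proves \eqref{density}.

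By \eqref{density}, the rescaled sets $Z$ converge to $S(\chi)$ locally in the Hausdorff sense. Moreover, by a covering argument and \eqref{decay1},
\begin{equation}\label{volume}
|\{\dist(\cdot,Z)\le s\}\cap B_r|\le Csr^{n-1}\quad(1\le s\le r),\qquad\int_{B_r}|\nabla U|\le Cr^{n-1}.
\end{equation}

We call a point \emph{regular} for a blow-down, or for $u$, in two cases: some tangent cone at it is constant or flat, or it is off the mirror (off $\partial\Omega$) and some tangent cone is a triple junction. By Almgren's stratification \cite{Wh}, the points where no tangent cone is invariant along a $(k+1)$-dimensional subspace form a set of dimension at most $k$. The same holds within the mirror, with subspaces of the mirror. A triple junction is not even with respect to a hyperplane containing its spine. Hence Lemma \ref{sharp}(ii) gives
\begin{equation}\label{strat}
\dim\{\text{triple junction points}\}\le n-2,\qquad\Ha^{n-2}(\{\text{nonregular points}\})=0 .
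\end{equation}
By evenness, a flat tangent cone at a point of the mirror is orthogonal to the mirror.

\step{2}{Approximation of a two-phase region by a graph.}

Let $I=(-r,r)$, let $G\subset\R^{n-1}$ be bounded and open, and let $G^*$ be its $r/2$-neighborhood. Let $C\le H\le r/10$. Assume that, in the $r$-neighborhood of $G\times I$, we have $|U-a_i|<\delta_0$ for $t<-H$ and $|U-a_j|<\delta_0$ for $t>H$. Define
\begin{gather*}
\bar q(x'):=\int_Iq_{e_n}\,dt,\qquad g(x'):=\frac1\sigma\int_I\big(\sigma1_{\{t>0\}}-\phi(U)\big)dt,\\
\cR:=\int_{G^*}(\bar q+\eps^2+e^{-cr})\,dx' .
\end{gather*}
For a function $k(x')$ let $z[k]:=z(t-k(x'))$. Let $\chi[k]$ be the partition equal to $a_i$ below the graph of $k$ and to $a_j$ above it.

We have $\int_I\nabla'(\phi(U))\,dt=-\sigma\nabla g$. By \eqref{decay1}, the number $\int_I\partial_t(\phi(U))\,dt\le\sigma$ differs from $\sigma$ by $O(\eps^2+e^{-cr})$. Since $e\ge|\nabla(\phi(U))|$, it follows that
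\begin{equation}\label{area}
\int_Ie\,dt=\sigma+\bar q+O(\eps^2+e^{-cr}),\qquad\bar q\ge\sigma\big(\sqrt{1+|\nabla g|^2}-1\big).
\end{equation}
We claim that there is a $C$-Lipschitz function $h$ with $|h|\le2H$ such that
\begin{gather}
|\{h\ne g\}\cap G|+\int_G\big(|\nabla h|^2+|\nabla(g-h)|\big)\le C\cR,\label{A1}\\
\|U-z[h]\|^2_{H^1(G\times I)}\le CH\cR,\label{A2}\\
\|U-\chi[g]\|_{L^1(G\times I)}\le C(|G|+r\cR),\label{A3}\\
\int_{G\times I}t^2e\le C\int_G(1+h^2)+Cr^2\cR .\label{A4}
\end{gather}

First take a slice $w=U(x',\cdot)$ with $\bar q(x')\le c_0$, where $c_0$ is small. Extend it to $\R$ by joining its endpoints to the wells on unit intervals. By \eqref{coercive} it is close to some $z(\cdot-b)$. By \eqref{center},
\[
\int_\R\big(\sigma1_{\{t>0\}}-\phi(z(t-b))\big)dt=\int_\R2t|z'(t-b)|^2dt=\sigma b .
\]
Since $|\nabla\phi|\le2\sqrt W$, we get $|g-b|\le C\|w-z(\cdot-b)\|_{L^2}+C(\eps^2+e^{-cr})$. Hence on such a slice
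\begin{equation}\label{goodslice}
\|w-z(\cdot-g)\|_{H^1(I)}^2\le C(\bar q+\eps^2+e^{-cr}).
\end{equation}
On an arbitrary slice, \eqref{decay1} gives $|g|\le2H$, and $\|w-z(\cdot-b)\|^2_{H^1(I)}\le CH$ for all $|b|\le2H$.

Let $F\subset G$ be the set where the averages of $\bar q$ over all centered balls of radius less than $r/2$ are at most $c_0$. Then $|G\setminus F|\le C\cR$. Since $|\nabla g|\le C(1+\bar q)$ and $|g|\le r$, the usual maximal function estimate shows that $g|_F$ is $C$-Lipschitz. Let $h$ be a Lipschitz extension with $|h|\le2H$. On $F$ we have $|\nabla g|^2\le C\bar q$ by \eqref{area}, and \eqref{A1} follows. To obtain \eqref{A2}--\eqref{A4}, use \eqref{goodslice} and \eqref{q1} on $F$. On $G\setminus F$ the slice integrals are bounded by $C(H+\bar q)$, $Cr$, and $Cr^2(1+\bar q)$, respectively.

We also record a gluing inequality. If $|k|\le r/2$ and $|w|\le C$, a Taylor expansion and the equation for $z$ give
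\begin{equation}\label{glue}
\begin{split}
E(z[k]+w;G\times I)\le{}&(\sigma+Ce^{-cr})|G|+\frac\sigma2\|\nabla k\|_{L^2}^2\\
&+C\|w\|_{H^1}\big(\|\nabla k\|_{L^2}+\|w\|_{H^1}\big).
\end{split}
\end{equation}

\step{3}{Harmonic approximation.}

Suppose that along a sequence $0\in Z$ and
\begin{equation}\label{harmhyp}
\delta^2:=r^{1-n}\int_{B_r}q_{e_n}\to0,\qquad\omega+(\eps r)^2+e^{-\sqrt r}=o(\delta^2).
\end{equation}
By \eqref{H2}, $|\phi(a_k)-\phi(a_l)|<\sigma_{kl}$ for $k\neq l$, unless $\{k,l\}=\{i,j\}$. So the blow-down is $\chi[0]$ in $B_1$. Step 2 therefore applies with $r/4$ in place of $r$, with $G=B'_{r/4}$ and $H=o(r)$, and we have $\cR\le C\delta^2r^{n-1}$.

Let $\hat h(x'):=(h(rx')-\bar h)/(\delta r)$, where $\bar h$ is the mean of $h$, and let $\hat g(x'):=(g(rx')-\bar h)/(\delta r)$. By \eqref{A1}, $\hat h\rightharpoonup h_\infty$ in $H^1(B'_{1/4})$ and $\hat g-\hat h\to0$ in $W^{1,1}$. We claim that $h_\infty$ is harmonic and that
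\begin{equation}\label{harm}
\delta^{-2}r^{1-n}\int_{B'_{sr}}\bar q\ \longrightarrow\ \frac\sigma2\int_{B'_s}|\nabla h_\infty|^2\qquad(0<s<1/4).
\end{equation}

The lower bound follows from \eqref{area} and the inequality $\sqrt{1+|p|^2}\ge\delta v\cdot p+\sqrt{1-\delta^2|v|^2}$, used with continuous fields $v$.

For the upper bound, let $\mathfrak m$ be the weak$^*$ limit of $|\nabla\hat h|^2dx'$. Take $s$ with $\mathfrak m(\partial B'_s)=0$, and let $h^*$ be the harmonic replacement of $h_\infty$ in $B'_s$. For small $\eta$, let $\hat k$ be equal to $h^*$ in $B'_s$, to $\hat h$ outside $B'_{s+\eta}$, and to a cutoff interpolation of $h_\infty$ and $\hat h$ in between. Let $k$ be the corresponding unscaled function, truncated at $\pm r/8$.

By \eqref{A2} there is a shell $\{\rho-1<|x'|<\rho\}$, lying between the radii $(s+\eta)r$ and $(s+2\eta)r$, over which
\[
\|U-z[h]\|^2_{H^1}\le CH\cR/(\eta r)=o(\delta^2r^{n-1}).
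\]
In $B'_\rho\times I$ put $V:=z[k]+\zeta(U-z[k])$, where $\zeta:=(1-\dist(\cdot,\partial(B'_\rho\times I)))^+$. Near the top and the bottom, $U-z[k]$ and its gradient are $O(\eps+e^{-cr})$. Also $\|U-V\|_{L^1}\le C\delta r^n$. Thus \eqref{almost}, \eqref{area}, \eqref{glue}, and \eqref{harmhyp} give
\[
\limsup\delta^{-2}r^{1-n}\int_{B'_{sr}}\bar q\le\frac\sigma2\int_{B'_s}|\nabla h^*|^2+C\,\mathfrak m\big(\overline{B'_{s+2\eta}}\setminus B'_s\big).
\]
Letting $\eta\to0$, we obtain $h^*=h_\infty$ and \eqref{harm}, first for a.e.\ $s$ and then for all $s$.

\step{4}{Decay of the excess and a Caccioppoli inequality.}

Let $\Exc(x,r):=\min_\nu r^{1-n}\int_{B_r(x)}q_\nu$. There is $\theta\in(0,1/4)$ such that, if $x\in Z$ and $\Exc(x,r)$ is small, then
\[
\Exc(x,\theta r)\le\theta^{9/5}\Exc(x,r)+C\big(\omega+(\eps r)^2+e^{-\sqrt r}\big).
\]
Indeed, a sequence of counterexamples satisfies \eqref{harmhyp} in suitable coordinates. Take $\nu$ parallel to $(-\delta\nabla h_\infty(0),1)$. By \eqref{harm},
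\[
\delta^{-2}r^{1-n}\int_{B'_{\theta r}\times I}q_\nu\to\frac\sigma2\int_{B'_\theta}|\nabla h_\infty-\nabla h_\infty(0)|^2\le C\theta^{n+1},
\]
which is a contradiction for small $\theta$.

We now iterate. If $x\in Z$ and $\Exc(x,r)+\eps r+1/r$ is small, then for $1\le s\le r$
\begin{align}
\Exc(x,s)&\le C(\Exc(x,r)+\eps r)(s/r)^{1/2}+Ce^{-\sqrt s},\label{decb}\\
\Exc(x,s)&\le C(s/r)^{9/5}+Ce^{-\sqrt s}\qquad\text{if }B_r(x)\subset\Omega_\eps .\label{deci}
\end{align}
We call $x\in Z$ \emph{$r$-flat} if $B_r(x)\subset\Omega_\eps$ and \eqref{deci} holds for some pair of phases.

Next let $B_{2r}\subset\Omega_\eps$ with $r\ge1$, and let $\chi$ be any flat partition with phases $a_i,a_j$ and normal $\nu$. We claim that
\begin{equation}\label{cacc}
r^{1-n}\int_{B_r}q_\nu\le C\Big[\Big(r^{-n}\int_{B_{2r}}|U-\chi|\Big)^2+r^{-2}+(\eps r)^2\Big].
\end{equation}
We first show that for every $\eta>0$ and every ball $B_\rho(y)\subset B_{2r}$,
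\[
\int_{B_{\rho/100}(y)}q_\nu\le\eta\int_{B_\rho(y)}q_\nu+C_\eta\rho^{n-1}\Big[\Big(\rho^{-n}\int_{B_\rho(y)}|U-\chi|\Big)^2+\rho^{-2}+(\eps\rho)^2\Big].
\]
Along a sequence of counterexamples the bracket is $o(\rho^{1-n}\int_{B_{\rho/100}(y)}q_\nu)$, so it tends to zero. By \eqref{decay1} there is $x\in Z\cap B_{\rho/50}(y)$. The blow-down is flat, so \eqref{harmhyp} holds in $B_{\rho/2}(x)$. By \eqref{A3} the limit $h_\infty$ is constant, and \eqref{harm} gives a contradiction.

Now multiply by $\rho^{n+1}$ and take $\eta$ small. Covering $B_{\rho/2}(y)$ by a bounded number of smaller balls, we absorb the first term on the right into $\sup\rho^{n+1}\int_{B_{\rho/2}(y)}q_\nu$, as in \cite{Si2}. This proves \eqref{cacc}.

\step{5}{Expansion of the discrepancy at a flat point.}

Let $x$ be $r$-flat with $r$ large. Put $\ell:=\log^3r$ and $f_0:=f(\eps x)$. We claim that in $B_\ell(x)$, for a suitable affine coordinate $t$,
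\begin{equation}\label{pointwise}
\xi=\eps\,\Xi(t)+O(\ell^{1/2}r^{-8/5}),\qquad e=2|z'(t)|^2+O(r^{-4/5}),
\end{equation}
where $|\Xi(t)|\le Ce^{-c|t|}$ and $\int_\R\Xi\,dt=f_0\cdot b_{ij}$.

Apply Step 2 at the scale $10\ell$. By \eqref{deci}, \eqref{A1}, \eqref{A2}, and Poincar\'e's inequality, $U$ is within $C\ell^Cr^{-9/10}$ in $L^2$ of a planar profile $z(t)$. Since $\eps\le1/r$, elliptic estimates give $\|U-z\|_{C^1(B_{8\ell}(x))}\le Cr^{-4/5}$.

Let $c_1:=2f_0\cdot(a_j-a_i)/\sigma$. By \eqref{H3} and the Fredholm alternative, $\mathcal L\psi=f_0-c_1z'$ has a bounded solution $\psi(t)$, which tends exponentially to $A_i^{-1}f_0$ and $A_j^{-1}f_0$ at the two ends. The function $w:=U-z-\eps\psi$ satisfies
\[
(-2\Delta'+\mathcal L)w=\eps c_1z'+O(r^{-8/5}).
\]
By \eqref{decay2}, $|w|+|\nabla w|\le Cr^{-8/5}$ for $2\ell\le|t|\le3\ell$. Cut $w$ off in this range, and write the result as $\alpha(x')z'+w^\perp$, with $w^\perp(x',\cdot)\perp z'$ in $L^2(\R)$.

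For $|x'|<4\ell$ we then have $(-2\Delta'+\mathcal L)w^\perp=F$, where $|F|\le Cr^{-8/5}$ and $\|F(x',\cdot)\|_{L^2}^2\le C\ell r^{-16/5}$. By the spectral gap of $\mathcal L$, the function $\varphi(x'):=\|w^\perp(x',\cdot)\|^2_{L^2}$ satisfies
\[
\Delta'\varphi\ge c\varphi-C\ell r^{-16/5}.
\]
Comparison with an exponential barrier gives $\varphi\le C\ell r^{-16/5}$ for $|x'|<2\ell$. Hence $|w^\perp|+|\nabla w^\perp|\le C\ell^{1/2}r^{-8/5}$ in $B_\ell(x)$.

With $v:=U-z$ we have $\xi=2(z'\cdot v_t-z''\cdot v)+O(r^{-8/5})$, and the component $\alpha(x')z'$ of $v$ does not contribute. This proves \eqref{pointwise} with $\Xi:=2(z'\cdot\psi'-z''\cdot\psi)$. Since $\Xi'=-z'\cdot\mathcal L\psi=-f_0\cdot z'+c_1|z'|^2$, we get $\int\Xi=-\int t\,\Xi'=f_0\cdot b_{ij}$ from \eqref{center}.

We use \eqref{pointwise} within distance $\ell$ of $Z$ and \eqref{decay1} elsewhere. In view of \eqref{volume}, if every point of $Z\cap B_{2r}\cap\overline\Omega_\eps$ is $r$-flat, then
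\begin{equation}\label{flatbound}
\int_{B_r\cap\Omega_\eps}|\xi|\le C\big(\eps r^{n-1}+r^{n-5/2}\big).
\end{equation}

\step{6}{Estimates near a set of codimension two, and at the boundary.}

Let $\fr\ge0$ be a $2$-Lipschitz function with $\fr\le Cr$ on $B_r$. Assume that
\begin{itemize}
\item[(C1)] for $C\le s\le r$, the set $\{\fr\le s\}\cap B_r\cap\Omega_\eps$ is covered by $C(r/s)^{n-2}$ balls of radius $s$;
\item[(C2)] every $x\in Z\cap B_{2r}\cap\overline\Omega_\eps$ with $\fr(x)\ge C$ is $c\,\fr(x)$-flat.
\end{itemize}
Cover each dyadic shell $\{s\le\fr\le2s\}$ by $C(r/s)^{n-2}$ balls of radius a small multiple of $s$, and apply \eqref{flatbound} to each ball. Summing, we find for $1\le s_1\le s_2$
\begin{equation}\label{whitney}
\int_{B_r\cap\Omega_\eps\cap\{s_1\le\fr\le s_2\}}|\xi|\le Cr^{n-2}\big(s_1^{-1/2}+\eps s_2\big),\qquad
\int_{B_r\cap\Omega_\eps}|\xi|\le Cr^{n-2}.
\end{equation}

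As a first application, let $0\in\partial\Omega_\eps$, let $Z$ meet $B_r$, and let $\nu_0$ be tangent to $\partial\Omega_\eps$ at $0$. Suppose that $r^{1-n}\int_{B_{20r}}q_{\nu_0}+\eps r+1/r$ is small. Put
\[
\fr:=\dist(\cdot,Z\cap\overline\Omega_\eps)+\dist(\cdot,\partial\Omega_\eps).
\]
Then (C2) follows from \eqref{decb} and \eqref{deci}.

To check (C1), note that $q_\nu+q_{\nu'}\ge\frac14|\nu-\nu'|^2e$. By \eqref{density}, the optimal directions in $B_s(x)$ and $B_{2s}(x)$, $x\in Z$, differ by at most $C\Exc(x,2s)^{1/2}$. By \eqref{decb} these differences are summable over dyadic $s$. So the optimal directions stay close to $\nu_0$ for all $s\ge C$. Hausdorff convergence of $Z$ under blow-down now yields
\[
|(x-\tilde x)\cdot\nu_0|\le\tfrac18|x-\tilde x|+C\qquad\text{for }x,\tilde x\in Z\cap B_{2r}\cap\overline\Omega_\eps .
\]
Points of $\partial\Omega_\eps\cap B_{2r}$ satisfy the same inequality with the normal at $0$ in place of $\nu_0$. The two directions are orthogonal, and (C1) follows.

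On $\{\fr\le\ell\}$, $\ell=\log^3r$, we use \eqref{q2}, \eqref{decb}, and (C1) to bound the integral of $|\xi|$ by $Cr^{n-2}\ell\,((\ell/r)^{1/4}+e^{-\sqrt\ell/2})$. Together with \eqref{whitney} this gives
\begin{equation}\label{contact}
\int_{B_r\cap\Omega_\eps\cap\{\fr\le s\}}|\xi|\le Cr^{n-2}\big(\eps s+1/\log r\big).
\end{equation}

\step{7}{A covering argument and the monotonicity formula.}

Let $\alpha\ge n-2$. Suppose that, for every blow-down sequence with centers $x$ and radii $r$, $\Ha^\alpha$-a.e.\ point of $\R^n$ has a neighborhood $B$ such that $r^{-\alpha}\int_{(x+rB)\cap\Omega_\eps}|\xi|$ is bounded. We claim that, for $r_0$ small enough,
\begin{equation}\label{cover}
\int_{B_r(x)\cap\Omega_\eps}|\xi|\le Cr^\alpha\qquad\text{for all }x\in\overline\Omega_\eps,\quad1\le r\le r_0/\eps .
\end{equation}
Let $\Theta<\infty$ be the best constant for a given $U$ and $r_0$. If the claim fails, then $\Theta\to\infty$ along a sequence with $r_0\to0$. Choose balls on which the integral is at least $\Theta r^\alpha/2$. Their radii tend to infinity, and we take a blow-down.

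Cover the exceptional set by open balls whose radii $\rho_l$ have $\sum\rho_l^\alpha$ small. Cover the other points by the neighborhoods $B$, and extract a finite subcover of $\overline B_1$. On the first family use the definition of $\Theta$. We obtain $\Theta/2\le\Theta/4+O(1)$, a contradiction.

The hypothesis holds near points with a constant or flat tangent cone, by \eqref{decay1}, \eqref{flatbound}, and Step 6. By \eqref{strat}, we conclude that \eqref{cover} holds with $\alpha=n-3/2$.

Now test the second equation in \eqref{EL} with radial fields. Since $\operatorname{tr}T=(n-1)e-\xi$, we get from \eqref{volume}, for balls in $\Omega_\eps$,
\[
\frac d{dr}\big(r^{1-n}E(U;B_r)\big)\ge-r^{-n}\int_{B_r}\xi-C\eps\ge-Cr^{-3/2}-C\eps .
\]
Hence, for $1\le s\le r$ and $B_r(x)\subset\Omega_\eps$,
\begin{equation}\label{mono}
s^{1-n}E(U;B_s(x))\le r^{1-n}E(U;B_r(x))+Cs^{-1/2}+C\eps r .
\end{equation}

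\step{8}{The diffuse junction set.}

Let $Y_0$ be a triple junction. In Steps 8--11 we assume that, for a small $\kappa$,
\begin{equation}\label{close}
B_{r/\kappa}\subset\Omega_\eps,\qquad1/\kappa\le r\le\kappa/\eps,\qquad r^{-n}\int_{B_{r/\kappa}}|U-Y_0|\le\kappa .
\end{equation}
For triple junctions $Y$ with the same phases as $Y_0$ set
\[
D(x,s;Y):=s^{-n}\int_{B_s(x)}|U-Y(\cdot-x)|,\qquad D(x,s):=\min_YD(x,s;Y).
\]
A ball $B_s(x)$ is \emph{good} if $D(x,s)\le\eta_0$. Here $\eta_0$ is as in Lemma \ref{sharp}, decreased if necessary.

Consider a sequence of good balls with $|x|,s\le100r$, with $s\to\infty$ and $\kappa\to0$. Its blow-down is a translate of a triple junction. This is clear if $s/r$ does not tend to zero. If $s/r\to0$, then by \eqref{mono} all density ratios of the blow-down are at most $\mu_{Y_0}(B_1)$, and Lemma \ref{sharp}(iii) applies. By \eqref{param} the spine passes within $C\eta_0<1/2$ of the origin.

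Consequently there are $R_0$ and $K_0$ such that, for small $\kappa$, every good ball $B_s(x)$ in this range with $s\ge R_0$ has two properties:
\begin{itemize}
\item $B_{s'}(x)$ is good for $K_0s\le s'\le K_0^2s$;
\item for some $\tilde x\in B_{s/2}(x)$, the ball $B_{s'}(\tilde x)$ is good for $s/4\le s'\le s/2$.
\end{itemize}
Let $\J:=\{p\in\overline B_{100r}:B_{R_0}(p)\text{ is good}\}$. By iterating the first property, $B_s(p)$ is good for $p\in\J$ and $K_0R_0\le s\le100r$. By iterating the second,
\begin{equation}\label{noholes}
B_s(x)\subset B_{100r}\text{ is good and }s\ge2R_0\quad\Longrightarrow\quad\dist(x,\J)\le s .
\end{equation}

We shall use two further facts. Given $Y$, write $x=(\bar x,y)\in\R^2\times\R^{n-2}$, so that $Y(x)=Y_2(\bar x)$. First, by \eqref{param},
\begin{equation}\label{offset}
|\bar p-\bar p'|\le Cs\big(D(p,2s;Y)+D(p',s;Y)\big)\qquad\text{if }|p-p'|\le s .
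\end{equation}
The second fact is the following.
\begin{itemize}
\item[(P)] Let $p_0\in\J$, $B_{s_1}(p_0)\subset B_{100r}$, and $s_0\ge4R_0$. Suppose that $D(p,s;Y)\le4^{-n}\eta_0$ for all $p\in\J\cap B_{s_1}(p_0)$ and $s_0\le s\le s_1$. Then every $y$ with $|y-y(p_0)|\le s_1/4$ satisfies $|y-y(p)|\le s_0$ for some $p\in\J\cap B_{s_1}(p_0)$.
\end{itemize}
Indeed, if $\rho:=|y-y(p)|>s_0$, then $B_{\rho/2}((\bar p,y))$ is good. By \eqref{noholes} we can replace $p$ with a point of $\J$ for which this distance is halved. Starting from $p_0$ and repeating, we move by less than $s_1$ in total.

\step{9}{Let $\beta:=9/10$. If $\kappa$ is small, then
\begin{equation}\label{jdecay}
D(p,s)\le C\big((s/r)^{1/2}+s^{-\beta}\big)\qquad\text{for }p\in\J\cap B_{10r},\quad1\le s\le90r .
\end{equation}}

Let $d_p:=100r-|p|$. It suffices to bound the supremum of
\[
\frac{D(p,s)}{(s/d_p)^{1/2}+s^{-\beta}}\qquad\text{over }p\in\J,\quad1\le s\le d_p .
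\]
Suppose that it tends to infinity along a sequence with $\kappa\to0$. Choose $(p_0,s)$ attaining half of it, and put $\delta:=D(p_0,s)$. Since $D$ is bounded, $s\to\infty$ and $s/d_{p_0}\to0$. Moreover
\begin{equation}\label{dominates}
s^{-\beta}+\eps s=o(\delta).
\end{equation}
The balls $B_{\theta s}(p_0)$ are eventually good for each fixed $\theta$. So the blow-down is a triple junction whose spine contains the origin, and $\delta\to0$.

Move $p_0$ to the origin, let $Y$ be optimal for $D(0,s)$, and use the coordinates $(\bar x,y)$ of $Y$. Fix $K\ge1$. By the choice of $(p_0,s)$, eventually
\[
D(p,\theta s)\le C\delta\max\{\theta^{1/2},\theta^{-\beta}\}\qquad\text{for }p\in\J\cap B_{Ks},\quad\delta\le\theta\le4K,
\]
with $C$ independent of $K$. Compare the optimal junctions on consecutive dyadic scales by means of \eqref{param}. For the same $p$ and $\theta$ this gives
\begin{equation}\label{star}
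D(0,Ks;Y)\le C\delta K^{1/2},\qquad D(p,\theta s;Y)\le C_K\delta\theta^{-\beta},\qquad|\bar p|\le C_K\delta s .
\end{equation}
Since $\delta^{1-\beta}\to0$ and $\delta s\to\infty$, property (P) applies with $s_0=\delta s$. Thus every point of the spine in $B_{Ks/4}$ is within $C_K\delta s$ of $\J$.

\smallskip\emph{The tube around the spine.} For fixed $\theta\in(0,1)$ let $\mathcal T_\theta:=\Delta_{\theta s}\times\{|y|<Ks/8\}$. Cover it by $C_K\theta^{2-n}$ balls of radius $C\theta s$ centered on $\J$. By \eqref{star},
\begin{equation}\label{tube1}
\int_{\mathcal T_\theta}|U-Y|\le C_K\delta\theta s^n .
\end{equation}
We also claim that
\begin{equation}\label{tube2}
\int_{\mathcal T_\theta}|\nabla U||\nabla_yU|\le\big(C_K\theta^{1-\beta}+o(1)\big)\delta s^{n-1}.
\end{equation}
Consider a dyadic shell $|\bar x|\sim\theta's$, where $K'\delta\le\theta'\le C\theta$ and $K'$ is large depending on $K$. Cover it by $C_K\theta'^{\,2-n}$ balls of radius $c\theta's$. On the double of each ball, $Y(\cdot-p)$ agrees with a flat partition, where $p$ is a nearby point of $\J$. By \eqref{cacc}, \eqref{q1}, \eqref{dominates}, and \eqref{star}, the integral of $|\nabla_yU|^2$ over the ball is at most $C_K\delta^2\theta'^{-2\beta}(\theta's)^{n-1}$. The shell therefore contributes at most $C_K\delta\theta'^{\,1-\beta}s^{n-1}$, and these bounds are summable.

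The remaining core $|\bar x|\le K'\delta s$ is covered by $C_K\delta^{2-n}$ balls of radius $C_K\delta s$ centered on $\J$. By \eqref{star}, their blow-downs all equal $Y$. By \eqref{stress}, each contributes $o((\delta s)^{n-1})$, uniformly. This proves \eqref{tube2}.

\smallskip\emph{The sheets.} Near the $l$-th sheet write $\bar x=\varrho\,\bt_l+t\,\bn_l$, and let $\mathbb H:=\{(\varrho,y):\varrho>0\}$. Over $s$ times any compact subset of $\mathbb H$, Step 2 applies, and $\cR=O(\delta^2s^{n-1})$ by \eqref{cacc}. By \eqref{A1} and \eqref{A3}, the heights $g_l(s\,\cdot)/(\delta s)$ converge in $L^1_{\rm loc}(\mathbb H)$ to functions $h_l\in H^1_{\rm loc}(\mathbb H)$, and their gradients converge weakly in $L^1_{\rm loc}$. By \eqref{star} and \eqref{A3},
\begin{equation}\label{hbounds}
\int_{\mathbb H\cap B_K}|h_l|\le CK^{n+1/2},\qquad
\int_{\mathbb H\cap B_\theta((0,y))}|h_l-\bar c(y)\cdot\bn_l|\le C\theta^{n-\beta}.
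\end{equation}
Here $\bar c(y)\in\R^2$ is a limit of $\bar p/(\delta s)$ for points $p\in\J$ with $p/s\to(0,y)$. We can take $\bar c(0)=0$. The second constant is locally uniform in $y$.

\smallskip\emph{The linearized equations.} Let $X_0\in C_c^\infty(\R^{n-2};\R^2)$. Let $\zeta_l,\tilde\zeta_l\in C_c^\infty(\overline{\mathbb H})$ be equal to $X_0\cdot\bn_l$ and $X_0\cdot\bt_l$, respectively, for small $\varrho$. Choose a smooth compactly supported field $X$ equal to $X_0(y)$ near the spine and to $\zeta_l\bn_l+\tilde\zeta_l\bt_l$ near the $l$-th sheet. By \eqref{EL}, \eqref{volume}, and \eqref{dominates},
\[
\int T:(\nabla X)(x/s)\,dx=O(\eps s^n)=o(\delta s^{n-1}).
\]
For small $\theta$, the contribution of $\mathcal T_\theta$ is controlled by \eqref{tube2}. The region away from the sheets is negligible by \eqref{decay1}. On the slab $\{\varrho>\theta s,\ |t|<c\theta s\}$ the integrand is
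\[
e\,\partial_\varrho\tilde\zeta_l-2U_\varrho\cdot\nabla'U\cdot\nabla\tilde\zeta_l-2U_t\cdot\nabla'U\cdot\nabla\zeta_l .
\]
By \eqref{q1} and \eqref{area}, its integral in $t$ is
\[
\sigma_l\partial_\varrho\tilde\zeta_l+\sigma_l\nabla g_l\cdot\nabla\zeta_l+O(\bar q+\eps^2+e^{-c\theta s}).
\]
The integrals of the first terms add up to zero, because $\sum\sigma_l\bt_l=0$. Dividing by $\delta s^{n-1}$ and passing to the limit, we obtain
\begin{equation}\label{linear}
\sum_l\sigma_l\int_{\{\varrho>\theta\}}\nabla h_l\cdot\nabla\zeta_l=O(\theta^{1-\beta}).
\end{equation}

Taking $X_0=0$ and letting $\theta\to0$, we see that each $h_l$ is harmonic. Then \eqref{hbounds} gives, locally uniformly in $y$,
\[
|h_l(\varrho,y)-\bar c(y)\cdot\bn_l|\le C\varrho^{1-\beta},\qquad|\nabla h_l|\le C\varrho^{-\beta}.
\]
Since $\sum\sigma_l\bn_l=0$, the function $\sum\sigma_lh_l$ vanishes on $\partial\mathbb H$. Its odd extension is therefore harmonic. Next take $\zeta_l=\zeta\cdot\bn_l$ in \eqref{linear}, where $\zeta$ is $\R^2$-valued and independent of $\varrho$ near $\partial\mathbb H$, and let $\theta\to0$. Since $\nabla h_l$ is locally integrable up to $\partial\mathbb H$, the resulting identity extends to all smooth compactly supported $\zeta$. So the even extension of $\sum\sigma_lh_l\bn_l$ is harmonic.

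By \eqref{hbounds} both extensions grow at most like $|x|^{3/2}$, so they are affine. They determine $(h_1,h_2,h_3)$, and $\bar c(0)=0$. Hence
\[
h_l=\alpha\varrho+\bn_l\cdot By
\]
for a number $\alpha$ and a matrix $B$. These are the normal displacements of the sheets under an infinitesimal rotation.

Let $Y'$ be obtained from $Y$ by the corresponding rotation of size $\delta$. By \eqref{A3} and \eqref{decay1}, $\int_{B_s\setminus\mathcal T_\theta}|U-Y'|=o(\delta s^n)$. By \eqref{tube1}, the integral over $B_s\cap\mathcal T_\theta$ is at most $C\delta\theta s^n$. For small $\theta$ this contradicts $D(0,s)=\delta$, and \eqref{jdecay} is proved.

\step{10}{Estimate \eqref{cover} holds with $\alpha=n-2$.}

We return to the coordinates $(\bar x,y)$ of $Y_0$. As $\kappa\to0$, the set $(\J\cap B_{10r})/r$ converges to the spine, by Step 8. Sum \eqref{jdecay} over the dyadic scales between $s$ and $\theta r$, using \eqref{param}, and let first $\kappa\to0$ and then $\theta\to0$. This gives
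\begin{equation}\label{fixed}
D(p,s;Y_0)\le Cs^{-\beta}+o(1)\qquad\text{as }\kappa\to0,
\end{equation}
uniformly for $p\in\J\cap B_{10r}$ and $1\le s\le90r$. For small $\kappa$, \eqref{offset} and (P) then imply
\begin{equation}\label{graph}
\begin{gathered}
|\bar p-\bar p'|\le\tfrac12|p-p'|+C\quad\text{for }p,p'\in\J\cap B_{10r},\\
\text{each }|y|\le2r\text{ is within }C\text{ of }y(p)\text{ for some }p\in\J\cap B_{10r}.
\end{gathered}
\end{equation}
Hence (C1) holds for $\fr:=\dist(\cdot,\J)$.

To check (C2), let $x\in Z\cap B_{2r}$ with $\rho:=\fr(x)$ large, and let $p\in\J$ be nearest to $x$. By \eqref{fixed} the ball $B_{\rho/2}((\bar p,y(x)))$ is good, so \eqref{noholes} forces $|\bar x-\bar p|\ge\rho/2$. Thus $Y_0(\cdot-p)$ agrees with a flat partition in $B_{2c\rho}(x)$. By \eqref{fixed}, \eqref{cacc}, and \eqref{deci}, the point $x$ is $c\rho$-flat.

So \eqref{whitney} holds under \eqref{close}. The hypothesis of Step 7 with $\alpha=n-2$ is now verified at every regular point, and the assertion follows from \eqref{strat}.

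\step{11}{The limit $\tau=\lim\tau(R)$ exists and is finite. Along any sequence satisfying \eqref{close} with $\kappa\to0$,
\begin{equation}\label{line}
r^{2-n}\int\zeta(x/r)\,\xi\,dx\ \longrightarrow\ \tau\int_{\R^{n-2}}\zeta(0,y)\,dy\qquad\text{for }\zeta\in C_c(B_1).
\end{equation}}

Fix a large $L$ and put $R:=L^{1/4}$. Tile $\R^{n-2}$ by cubes $Q$ of side $L$, and consider those that meet $\{|y|<r\}$. If $n=2$, then $Q$ is a point and $|Q|=1$. In this step $o(1)$ refers to the limit $\kappa\to0$ followed by $L\to\infty$, uniformly in $Q$.

By \eqref{fixed}, \eqref{graph}, and \eqref{offset}, the points of $\J\cap B_{10r}$ over $3Q$ have the same coordinate $\bar x$ up to $CL^{1/10}$. Translate in $\bar x$ so that one of them has $\bar x=0$. Then
\[
R^{-n}\int_{B_{CR}((0,y))}|U-Y_0|\le CL^{1/10}/R\qquad\text{for }y\in2Q .
\]
Apply Step 2 on each sheet, with $G=(R,5R)\times Q$ and half-height $cR$. By \eqref{cacc}, $\cR\le CL^{1/5}R^{-1}|Q|=o(1)|Q|$. By \eqref{A1}, \eqref{A3}, Poincar\'e's inequality on cubes of side comparable to $R$, and \eqref{A4},
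\begin{equation}\label{small}
\cR+\int_G\big(|\nabla h|^2+R^{-2}h^2\big)+R^{-2}\int_{G\times I}t^2e=o(1)|Q| .
\end{equation}
The part of $(\Delta_{5R}\setminus\Delta_R)\times Q$ outside the three slabs is negligible by \eqref{decay1}. Define
\[
\mathcal A:=E(U;\Delta_R\times Q)-\sigma_*R|Q|,\qquad\mathcal B:=\int_{\Delta_R\times Q}|\nabla_yU|^2 .
\]

\smallskip\emph{Comparison with the cell problem.} In the next two constructions we replace $z_l$ by $z_l^{3R}$, at a negligible cost. The maps $z_l[k]$ then extend by the wells outside the slabs.

By \eqref{A2} there is a layer $(\Delta_{\rho+1}\setminus\Delta_\rho)\times Q$, with $R<\rho<2R-1$, in which $\|U-z_l[h]\|_{H^1}^2=o(1)|Q|$. Let $V=U$ inside this layer, and interpolate linearly to $z_l[h]$ across it. Outside it let $V=z_l[k]$, where $k$ is $h$ multiplied by a cutoff that decreases from $1$ to $0$ as $\varrho$ goes from $2R$ to $3R$. By \eqref{area}, \eqref{glue}, and \eqref{small}, the energy of $V$ in $(\Delta_{3R}\setminus\Delta_R)\times Q$ is at most $(2\sigma_*R+o(1))|Q|$. Each slice $V(\cdot,y)$ is admissible for $\tau(3R)$. Therefore
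\[
\mathcal A-\mathcal B\ge(\tau(3R)-o(1))|Q| .
\]

Conversely, let $V$ be a minimizer for $\tau(3R)$ in $\Delta_{3R}\times Q$, independent of $y$. It is bounded, by truncation. Continue it by $z_l[k]$, where now $k$ passes from $0$ to $h$ as $\varrho$ goes from $3R$ to $4R$. Join it to $U$ in a suitable unit layer between $4R$ and $5R$. Finally, interpolate with $U$ within distance one of $\Delta_{5R}\times\partial Q$. This last change costs at most $CR^2L^{n-3}=o(1)|Q|$. Since $\eps\to0$ for fixed $L$, \eqref{almost} and \eqref{area} give
\[
\mathcal A\le(\tau(3R)+o(1))|Q| .
\]
It follows that
\begin{equation}\label{AB}
\mathcal A=(\tau(3R)+o(1))|Q|,\qquad\mathcal B=o(1)|Q| .
\end{equation}

\smallskip\emph{A Pohozaev identity.} Let $\eta$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Test the second equation in \eqref{EL} with the field $\eta(\max_l\bar x\cdot\bt_l/R)\,\bar x$, multiplied by a cutoff in $y$ that drops to zero within distance one of $\partial Q$. The latter cutoff produces an error $O(R^3L^{n-3})=o(1)|Q|$.

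The trace of $T$ in the variables $\bar x$ is $e-\xi+2|\nabla_yU|^2$. On the slabs, the term containing $\eta'$ is
\[
R^{-1}\eta'(\varrho/R)\big(\varrho\,(e-2|U_\varrho|^2)-2t\,U_t\cdot U_\varrho\big).
\]
By \eqref{q1}, \eqref{area}, and \eqref{small}, its total integral is $-\sigma_*|Q|\int_0^\infty\eta(\varrho/R)\,d\varrho+o(1)|Q|$.

In $(\Delta_{2R}\setminus\Delta_R)\times Q$, the integral of $\eta e$ is $\sigma_*|Q|\int_R^{2R}\eta(\varrho/R)\,d\varrho+o(1)|Q|$. The integrals of $|\nabla_yU|^2$ and $|\xi|$ over that region are $o(1)|Q|$, by \eqref{small} and \eqref{flatbound}. With \eqref{AB} we conclude that
\[
\int_{\Delta_R\times Q}\xi=\mathcal A+2\mathcal B+o(1)|Q|=(\tau(3R)+o(1))|Q| .
\]

The prisms $\Delta_R\times Q$, each with its own translation, cover $\{\dist(\cdot,\J)\le cR\}\cap B_r$. By \eqref{whitney}, the rest of $B_r$ contributes at most $Cr^{n-2}(R^{-1/2}+\eps r)$. Summing over $Q$, we find that the left side of \eqref{line} equals $\tau(3R)\int\zeta(0,y)\,dy+o(1)$. That left side is bounded and does not depend on $L$. So $\tau(R)$ has a finite limit, and \eqref{line} holds.

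\step{12}{Conclusion.}

By Step 10, $\int_{B_\rho(x)\cap\Omega}|\xi_\eps(u_\eps)|\le C\rho^{n-2}$ for $\eps\le\rho\le r_0$. Along a subsequence, $\xi_\eps(u_\eps)\,dx$ therefore converges to a finite measure $\xi_*$ on $\overline\Omega$ with $|\xi_*|(B_\rho)\le C\rho^{n-2}$. By \eqref{strat}, $\xi_*$ is concentrated on the regular points of $u$. We identify it near such a point $x_0$.

Suppose that a tangent cone at $x_0$ is constant. Then $\eps Z$ eventually avoids a neighborhood of $x_0$. There $\xi_\eps(u_\eps)$ is bounded by \eqref{decay1}, and it converges to $-\frac12f\cdot A_i^{-1}f$ in $\Omega$ by \eqref{decay2}.

Suppose that $x_0\in\Omega$ has a flat tangent cone. All nearby points of $Z$ are then $r$-flat with $r=\rho/\eps$, for a fixed small $\rho$. By \eqref{pointwise}, near $Z$ the function
\[
\xi-\eps\,\sigma_{ij}^{-1}(f_\eps\cdot b_{ij})\,e
\]
equals $\eps$ times an exponentially decaying function of $t$ with zero integral, up to $O(\ell^{1/2}\eps^{8/5})$. Mollify it at the scale $\ell/4$, which does not affect the weak limit in the original variables. Within distance $\ell/2$ of $Z$ the result is $O(\eps\ell^{-2}+\ell^{1/2}\eps^{8/5})$. In the original variables this region has volume $O(\eps\ell)$, so its contribution tends to zero after division by $\eps^2$. Elsewhere \eqref{decay2} applies. Since the energy measures converge to $\mu_u$, the measure $\xi_*$ is given near $x_0$ by the first two terms of \eqref{limitmeasure}.

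Suppose that $x_0\in\partial\Omega$ has a flat tangent cone. By \eqref{contact}, near $x_0$ the $s$-neighborhood of $S(u)\cap\partial\Omega$ has $|\xi_*|$-measure $O(s)$. Hence $\xi_*$ does not charge $\partial\Omega$ near $x_0$.

Finally, let $x_0\in J_{ijk}$. Then \eqref{close} holds around $x_0/\eps$ with $r=\rho/\eps$, for a suitable small $\rho$. By \eqref{graph}, the sets $\eps\J$ converge near $x_0$ to a Lipschitz graph over the spine. By \eqref{jdecay}, all tangent cones of $u$ at points of this graph are triple junctions. By (C2), the tangent cones at the other nearby points are constant or flat. So $J_{ijk}$ is locally this graph, and $\xi_*|_{J_{ijk}}$ has a bounded density with respect to $\Ha^{n-2}$. By the previous cases, the remaining part of $\xi_*$ has mass $O(s^{n-1})$ in small balls of radius $s$. Blow up at a Lebesgue point of the density, and apply \eqref{line} along a diagonal sequence with a radial $\zeta$. This shows that the density is $\tau_{ijk}$.

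Thus $\xi_*$ is the measure \eqref{limitmeasure}, and it does not depend on the subsequence.
\end{proof}

\section{The Liminf Inequality}

Let $\mathcal M$ be the set of minimizers of $\F_0$, which is compact in $L^1$. For $u\in\mathcal M$ and $\gamma\in\V^\perp$ write $\mathcal K_\gamma(u):=\mathcal K(u,\lambda(u)+\gamma)$.

\begin{theorem}\label{liminf}
If $v_\eps$ satisfies \eqref{mass} and $v_\eps\to u_0\in\mathcal M$ in $L^1$, then
\[
\liminf_{\eps\to0+}\frac{\F_\eps(v_\eps)-\min\F_0}\eps\ge\mathcal K_\gamma(u_0)\qquad\text{for every }\gamma\in\V^\perp .
\]
\end{theorem}

\begin{proof}
We compare $v_\eps$ with the minimizers of a penalized problem, to which Theorem \ref{disc} applies.

\step{1}{The penalized problem.}

Let
\[
g(v):=\int_\Omega\int_\Omega e^{-|x-x'|^2}(v-u_0)(x)\cdot(v-u_0)(x')\,dx\,dx',\qquad\mathcal G:=\frac g{1+g}.
\]
The functional $\mathcal G$ is Lipschitz on $L^1$, takes values in $[0,1)$, and vanishes only at $u_0$. Its gradient $\mathcal G'(v)$ is bounded in $C^2(\overline\Omega)$ for bounded $v$, and it tends to zero as $v\to u_0$ in $L^1$.

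Let $\Pi$ be the orthogonal projection onto $\V$, and let $\mathsf m(v):=\int_\Omega v-m$. For $\alpha\in\{0,1\}$, $K\ge0$, and $\Lambda_0>0$, set
\begin{equation}\label{penal}
M(\eps):=\min_{v\in H^1}\Big\{\mathcal E_\eps(v)-\gamma\cdot\mathsf m(v)+\Lambda_0|\Pi\mathsf m(v)|+(\alpha+\eps K)\,\mathcal G(v)\Big\}.
\end{equation}
A minimizer $u_\eps$ exists by \eqref{H1}. An unconstrained recovery sequence for $u_0$ shows that $\limsup_{\eps\to0}M(\eps)\le\min\F_0$.

Radial truncation at the level $M_0$ lowers $\mathcal E_\eps$ by at least $c/\eps$ times the $L^1$ norm of the change. Hence $|u_\eps|\le M_0$ for small $\eps$. It follows that $u_\eps$ is admissible, with forcing
\[
f_\eps=\lambda_\eps+\gamma-(\alpha+\eps K)\,\mathcal G'(u_\eps),\qquad\lambda_\eps\in\V,\quad|\lambda_\eps|\le\Lambda_0 .
\]
Moreover $|\lambda_\eps|=\Lambda_0$ if $\Pi\mathsf m(u_\eps)\ne0$. For $X\in C_c^\infty(\Omega;\R^n)$, equation \eqref{EL} reads
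\begin{equation}\label{inner}
\begin{split}
\int_\Omega\Big[\Big(\frac{W(u_\eps)}\eps+\eps|\nabla u_\eps|^2\Big)\mathrm{Id}-2\eps(\nabla u_\eps)^T\nabla u_\eps\Big]:\nabla X\qquad\\
=\int_\Omega u_\eps\cdot\big(f_\eps\dv X+(X\cdot\nabla)f_\eps\big).
\end{split}
\end{equation}

We claim that there is $\Lambda_0$, independent of $u_0\in\mathcal M$, such that $\Pi\mathsf m(u_\eps)=0$ for all small $\eps$. Otherwise we find counterexamples with $\Lambda_0\to\infty$, and with $\eps\to0$ so fast that the maps and their energies are bounded. They converge to a partition $u$ of mass $m$. Divide \eqref{inner} by $\Lambda_0$ and pass to the limit. This yields a unit vector of $\V$ orthogonal to all the vectors $\int u\dv X$, contrary to \eqref{H4}. We fix such a $\Lambda_0$.

\step{2}{The derivative of the minimum value.}

By Step 1 and the first order $\Gamma$-convergence, $M(\eps)\to\min\F_0$. Every sequence $u_\eps$ with $\eps\to0$ has a subsequence converging to some $u\in\mathcal M$, and $u=u_0$ if $\alpha=1$. Passing to the limit in \eqref{inner} by \eqref{stress}, and comparing with \eqref{laplace}, we get $f_\eps\to\lambda(u)+\gamma$. By Theorem \ref{disc},
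\begin{equation}\label{xilimit}
\int_\Omega\xi_\eps(u_\eps)\,dx\to\mathcal K_\gamma(u).
\end{equation}

The function $M$ is locally Lipschitz for $\eps>0$. For fixed $v=u_\eps$, the expression in \eqref{penal} is a smooth function of the parameter which touches $M$ from above at $\eps$. Hence, at every point of differentiability,
\[
M'(\eps)=\int_\Omega\xi_\eps(u_\eps)\,dx+K\,\mathcal G(u_\eps).
\]
We integrate from $0$ to $\eps$ and use \eqref{xilimit}. For $\alpha=1$ and $K=0$ this gives
\begin{equation}\label{expand1}
M(\eps)=\min\F_0+\eps\,\mathcal K_\gamma(u_0)+o(\eps).
\end{equation}
For $\alpha=0$ it gives
\begin{equation}\label{expand0}
\liminf_{\eps\to0+}\frac{M(\eps)-\min\F_0}\eps\ge\inf_{\mathcal M}\,(\mathcal K_\gamma+K\mathcal G).
\end{equation}

\step{3}{The function $\mathcal K_\gamma$ is continuous on $\mathcal M$.}

Let $u^j\to u$ in $\mathcal M$. Consider \eqref{penal} with $u_0=u^j$, $\alpha=1$, and $K=0$. The minimizers are admissible with a constant $\Lambda$ independent of $j$. Choose $\eps_j\to0$ so fast that the minimizer, its forcing, and the integral in \eqref{xilimit} are within $1/j$ of their limits. These minimizers converge to $u$, and by \eqref{inner} their forcings converge to $\lambda(u)+\gamma$. Theorem \ref{disc} gives $\mathcal K_\gamma(u^j)\to\mathcal K_\gamma(u)$.

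\step{4}{Conclusion.}

Take $\alpha=0$. Since $\mathsf m(v_\eps)=0$, we have $\F_\eps(v_\eps)\ge M(\eps)-\eps K\mathcal G(v_\eps)$, and $\mathcal G(v_\eps)\to0$. By \eqref{expand0}, the lower limit in the statement is at least $\inf_{\mathcal M}(\mathcal K_\gamma+K\mathcal G)$. By Step 3 and the compactness of $\mathcal M$, this infimum tends to $\mathcal K_\gamma(u_0)$ as $K\to\infty$.
\end{proof}

\section{The Limsup Inequality}

\begin{theorem}\label{limsup}
For every $u_0\in\mathcal M$ there are maps $v_\eps\to u_0$ in $L^1$ that satisfy \eqref{mass} and
\[
\limsup_{\eps\to0+}\frac{\F_\eps(v_\eps)-\min\F_0}\eps\le\max_{\gamma\in\V^\perp}\mathcal K_\gamma(u_0).
\]
\end{theorem}

\begin{proof}
The function $\gamma\mapsto\mathcal K_\gamma(u_0)$ is a strictly concave quadratic polynomial on $\V^\perp$. Let $\gamma_0$ be its maximum point. Denote by $M_\gamma(\eps)$ the minimum \eqref{penal} with $\alpha=1$ and $K=0$, and let $u_\eps$ be a minimizer for $\gamma=\gamma_0$. Then $u_\eps\to u_0$, and $\Pi\mathsf m(u_\eps)=0$ for small $\eps$. Only the component of the mass in $\V^\perp$ has to be corrected.

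Using $u_\eps$ as a competitor for another $\gamma\in\V^\perp$, we find
\[
M_\gamma(\eps)\le M_{\gamma_0}(\eps)-(\gamma-\gamma_0)\cdot\mathsf m(u_\eps).
\]
By \eqref{expand1},
\[
\limsup_{\eps\to0+}\,(\gamma-\gamma_0)\cdot\frac{\mathsf m(u_\eps)}\eps\le\mathcal K_{\gamma_0}(u_0)-\mathcal K_\gamma(u_0)\le C|\gamma-\gamma_0|^2 .
\]
Since $\gamma$ is arbitrary, $\mathsf m(u_\eps)=o(\eps)$.

Put $c_\eps:=\mathsf m(u_\eps)/|\Omega|$ and $v_\eps:=u_\eps-c_\eps$. Then $v_\eps$ satisfies \eqref{mass}. Integrating \eqref{adm2} over $\Omega$ gives $\eps^{-1}\int_\Omega\nabla W(u_\eps)=\int_\Omega f_\eps=O(1)$. Hence, by Taylor's formula,
\[
\F_\eps(v_\eps)\le\mathcal E_\eps(u_\eps)+C|c_\eps|+C|c_\eps|^2/\eps\le M_{\gamma_0}(\eps)+o(\eps).
\]
The assertion now follows from \eqref{expand1}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ABS} G. Alberti, G. Bouchitt\'e, P. Seppecher, Phase transition with the line-tension effect, \emph{Arch. Rational Mech. Anal.} 144 (1998).

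\bibitem{AF} N. D. Alikakos, G. Fusco, Density estimates for vector minimizers and applications, \emph{Discrete Contin. Dyn. Syst.} 35 (2015).

\bibitem{AG} N. D. Alikakos, Z. Geng, On the triple junction problem on the plane without symmetry hypotheses, arXiv:2210.17134.

\bibitem{AB} G. Anzellotti, S. Baldo, Asymptotic development by $\Gamma$-convergence, \emph{Appl. Math. Optim.} 27 (1993).

\bibitem{Ba} S. Baldo, Minimal interface criterion for phase transitions in mixtures of Cahn--Hilliard fluids, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7 (1990).

\bibitem{CS} F. Colasanto, P. Steinke, Second-order $\Gamma$-limit for the Cahn--Hilliard functional with Dirichlet boundary conditions, arXiv:2510.15431.

\bibitem{DFL} G. Dal Maso, I. Fonseca, G. Leoni, Second order asymptotic development for the anisotropic Cahn--Hilliard functional, \emph{Calc. Var. Partial Differential Equations} 54 (2015); arXiv:1406.4733.

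\bibitem{FKL} I. Fonseca, L. Kreutz, G. Leoni, Second-order $\Gamma$-limit for the Cahn--Hilliard functional with Dirichlet boundary conditions, I and II, arXiv:2501.10452 and arXiv:2501.09036.

\bibitem{FT} I. Fonseca, L. Tartar, The gradient theory of phase transitions for systems with two potential wells, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 111 (1989).

\bibitem{Fr} T. Frankel, On the fundamental group of a compact minimal submanifold, \emph{Ann. of Math.} 83 (1966).

\bibitem{Ge} Z. Geng, Classification of minimizing solutions to a two-dimensional Allen--Cahn system, arXiv:2607.19671.

\bibitem{KB} J. Kerins, M. Boiteux, Applications of Noether's theorem to inhomogeneous fluids, \emph{Physica A} 117 (1983).

\bibitem{Le} G. P. Leonardi, Infiltrations in immiscible fluids systems, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 131 (2001).

\bibitem{LM1} G. Leoni, R. Murray, Second-order $\Gamma$-limit for the Cahn--Hilliard functional, \emph{Arch. Ration. Mech. Anal.} 219 (2016); arXiv:1503.07272.

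\bibitem{LM2} G. Leoni, R. Murray, A note regarding second-order $\Gamma$-limits for the Cahn--Hilliard functional, arXiv:1705.00606.

\bibitem{LWS} C.-Y. Lin, M. Widom, R. F. Sekerka, Mean-field density functional theory of a three-phase contact line, arXiv:1111.2884.

\bibitem{LuM} S. Luckhaus, L. Modica, The Gibbs--Thompson relation within the gradient theory of phase transitions, \emph{Arch. Rational Mech. Anal.} 107 (1989).

\bibitem{Ma} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem{Mo} L. Modica, The gradient theory of phase transitions and the minimal interface criterion, \emph{Arch. Rational Mech. Anal.} 98 (1987).

\bibitem{RW} J. S. Rowlinson, B. Widom, \emph{Molecular Theory of Capillarity}, Clarendon Press, 1982.

\bibitem{SS} \'E. Sandier, P. Sternberg, Allen--Cahn solutions with triple junction structure at infinity, arXiv:2305.13474.

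\bibitem{Sa} O. Savin, Regularity of flat level sets in phase transitions, \emph{Ann. of Math.} 169 (2009).

\bibitem{Sc} M. Schatzman, Asymmetric heteroclinic double layers, \emph{ESAIM Control Optim. Calc. Var.} 8 (2002).

\bibitem{Si1} L. Simon, Cylindrical tangent cones and the singular set of minimal submanifolds, \emph{J. Differential Geom.} 38 (1993).

\bibitem{Si2} L. Simon, Schauder estimates by scaling, \emph{Calc. Var. Partial Differential Equations} 5 (1997).

\bibitem{St} P. Sternberg, The effect of a singular perturbation on nonconvex variational problems, \emph{Arch. Rational Mech. Anal.} 101 (1988).

\bibitem{Str} M. Struwe, On the asymptotic behavior of minimizers of the Ginzburg--Landau model in 2 dimensions, \emph{Differential Integral Equations} 7 (1994).

\bibitem{Wa} K. Wang, A new proof of Savin's theorem on Allen--Cahn equations, \emph{J. Eur. Math. Soc.} 19 (2017).

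\bibitem{Wh} B. White, Stratification of minimal surfaces, mean curvature flows, and harmonic maps, \emph{J. Reine Angew. Math.} 488 (1997).

\end{thebibliography}

\end{document}
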